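\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm,enumerate}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\C{\mathbb C}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\oL}{\overline L}
\newcommand{\oM}{\overline M}
\newcommand{\oN}{\overline N}
\newcommand{\oA}{\overline A}
\newcommand{\oB}{\overline B}
\newcommand{\oD}{\overline D}
\newcommand{\hh}{\mathfrak h}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{conjecture}{Conjecture}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\begin{document}
\title[Uniform Zilber--Pink for products of curves]{Uniform Zilber--Pink bounds for products of curves with arbitrary reduction}
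\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a curve of genus $g\geq 6n$ over a number field of degree $d$, embedded in its Jacobian by a rational point. We prove that the linearly dependent $n$-tuples of algebraic points of $X$ lie on a hypersurface of $X^n$ whose degree is bounded in terms of $g$ and $d$. For geometrically simple Jacobians $g\geq 4n-1$ suffices. Nothing is assumed about the reduction of $X$ or its Mordell--Weil rank. The proof combines the Chabauty--Coleman method with a form of Vojta's method which is uniform in both the curve and the relation.
\end{abstract}
\maketitle

Let $X$ be a smooth projective geometrically connected curve of genus $g\geq2$ over a field $K$ of characteristic zero. Let $J$ be its Jacobian, and $\iota:X\to J$ the embedding attached to a point $b\in X(K)$. Write $X^n(\overline K)_{\rk<n}$ for the set of tuples $(x_1,\dots,x_n)$ such that $\sum m_i\iota(x_i)=0$ for some non-zero $m\in\Z^n$. This set is Zariski dense if $n\geq g$, and the Zilber--Pink conjecture predicts that it is not dense if $n<g$. For $n=1$ it is the set of torsion points of $X$, whose size is bounded in terms of $g$ by K\"uhne's theorem \cite{Kuhne}. The natural statement for all $n$ is the following. Degrees in $X^n$ are taken with respect to $K_X^{\boxtimes n}$, and are summed over irreducible components.

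\begin{conjecture}\label{conj}
If $n<g$, then $X^n(\overline K)_{\rk<n}$ lies on a hypersurface of $X^n$ whose degree is bounded in terms of $g$.
\end{conjecture}

Theorem 1 of Dogra's paper \cite{Dogra} gives non-density when $X$ has sufficiently degenerate stable reduction at a prime. Its hypothesis forces $g\geq4n$ (Remark \ref{rmk:range}). Recently Barroero, Dill and K\"uhne \cite{BDK} treated the relations $y=mx$ on a product of two curves, and a preprint of OpenAI \cite{OpenAI} gives a proof of the Zilber--Pink conjecture for abelian varieties over $\Qb$, which extends to $\C$ by \cite{BD}. These results concern a fixed abelian variety, and give no bound which is uniform in $X$. For recent $p$-adic results see \cite{DP,DS}. A proof of Zilber--Pink for mixed Shimura varieties has been announced by Alp\"oge, as reported in \cite{semiab}, but to our knowledge has not appeared. None of these results is used below.

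\subsection{Statement of results}
We remove the hypothesis on the reduction, and at the same time make the conclusion uniform in $X$. We work under the condition
\begin{equation}\tag{$*$}\label{star}
g\geq 6n-4,\quad\text{or $J_{\overline K}$ has no non-zero abelian subvariety of dimension $<n$.}
\end{equation}

\begin{theorem}\label{thm:main}
Let $K$ be a finite extension of $\Q_p$, and let $n\geq1$, $r\geq0$ and $g\geq 4n+r-1$. There is a constant $c(g,K)$ with the following property. Let $X/K$ be a curve of genus $g$ satisfying \eqref{star}, let $b\in X(K)$, and let $\Gamma\subset J(K)$ be a subgroup of rank at most $r$. Then
\[
\Big\{x\in X^n(\overline K):\ \sum m_i\iota(x_i)\in\Gamma\text{ for some non-zero }m\in\Z^n\Big\}
\]
lies on a hypersurface of $X^n$ of degree at most $c(g,K)$.
\end{theorem}

Since $\Q_2$ has finitely many extensions of each degree, the case $\Gamma=0$ gives:

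\begin{corollary}
Let $K$ be a number field of degree $d$, let $X/K$ have genus $g$, and let $b\in X(K)$ and $n\geq2$. Suppose that $g\geq 6n-4$, or that $J$ is geometrically simple and $g\geq4n-1$. Then $X^n(\Qb)_{\rk<n}$ lies on a hypersurface of degree at most $c(g,d)$.
\end{corollary}

The passage from $K$-points to $\overline K$-points rests on the next theorem. Its bound is independent of the curve, the field and the coefficients.

\begin{theorem}\label{thm:fibres}
Let $g\geq3n$. There is a constant $c(g)$ such that every complex curve $X$ of genus $g$ satisfying \eqref{star} has a dense open subset $U_n(X)\subset X^n$ with the following properties.
\begin{enumerate}
\item It is defined over any field of definition of $X$, and its complement has degree at most $c(g)$.
\item For all non-zero integers $m_1,\dots,m_n$, every fibre of the map
\[
U_n(X)(\C)\to J(\C)\otimes\Q,\qquad x\mapsto \textstyle\sum m_i\iota(x_i)
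\]
has at most $c(g)$ elements.
\end{enumerate}
\end{theorem}

\begin{remark}
We do not prove Conjecture \ref{conj} in full. The bound in Theorem \ref{thm:main} depends on $K$, and $n$ is limited to a fixed proportion of $g$. The constants are not made explicit.
\end{remark}

\subsection{The methods of Chabauty and Vojta}
Section \ref{sec:padic} treats $K$-points. It combines abelian integrals with Ax--Schanuel as in \cite{Dogra1,Dogra}, and handles annuli in the manner of Stoll \cite{Stoll} and Katz, Rabinoff and Zureick-Brown \cite{KRZB}.

Sections \ref{sec:height} and \ref{sec:vojta} prove Theorem \ref{thm:fibres} by the method of Vojta \cite{Vojta} and Faltings \cite{Faltings}. A lower bound of Bogomolov type supplies a small section, and the product theorem controls its zeros. For a fixed abelian variety this is the strategy of \cite{BDK} and \cite{OpenAI}, and the latter also uses minimal auxiliary products and a comparison of measures on one factor. What we add is a lower bound, Proposition \ref{prop:volume}, proportional to the heights of the curve and of the auxiliary subvarieties, however unbalanced the $m_i$ are. It therefore absorbs the error terms as $X$ varies. Our use of Betti forms and Deligne pairings comes from the work on uniform Mordell--Lang \cite{DGH,Kuhne,Yuan21}.

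\section{The proof for $K$-points}\label{sec:padic}

\subsection{Ax--Schanuel and general tuples}
For an irreducible subvariety $V$ of an abelian variety, let $B(V)$ be the abelian subvariety generated by $V-V$. We regard $X^I$ as a subvariety of $J^I$.

\begin{theorem}[Ax \cite{Ax}, see also \cite{Kirby}]\label{thm:ax}
Let $A$ be an abelian variety over an algebraically closed field $\Omega$ of characteristic zero. Let $\gamma\in A(\Omega[[\zeta_1,\dots,\zeta_e]])$ have Zariski closure $V$, and let $\lambda$ be a formal primitive of the pullback by $\gamma$ of a basis of invariant differentials. Then
$\operatorname{trdeg}_\Omega\Omega(\gamma,\lambda)\geq\dim B(V)+\operatorname{rank}d\gamma$.
\end{theorem}

Call $x\in X^n(\C)$ \emph{general} if:
\begin{enumerate}
\item[(G1)] the $x_i$ are distinct and $h^0(X,\mathcal O(3x_1+\dots+3x_n))=1$;
\item[(G2)] for each non-empty $I\subset\{1,\dots,n\}$, and each irreducible $V\subset X^I$ through $(x_i)_{i\in I}$ on which no coordinate is constant, $\codim_{J^I}B(V)\leq |I|-\dim V$.
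\end{enumerate}
Let $\mathcal M/\Q$ be the moduli scheme of genus $g$ curves with a basis of $J[3]$, and $\mathcal X^n\to\mathcal M$ the $n$th fibre power of the universal curve. The following is a form of the weak Zilber--Pink theorem (compare \cite{Kirby}).

\begin{lemma}\label{lem:general}
If $g\geq3n$, there is a constructible set $\mathcal U\subset\mathcal X^n$, defined over $\Q$, whose fibres over $\mathcal M$ are open and dense and whose complex points are general.
\end{lemma}
\begin{proof}
Condition (G1) is open. It holds somewhere on each fibre, because a linear series in characteristic zero has finitely many inflection points. By Noetherian induction it remains to show, for each irreducible $\Q$-subvariety $S\subset\mathcal M$ and each $I$ and $e$, that the subvarieties $V$ of dimension $e$ violating (G2) lie in a proper $\Q$-closed subset of $\mathcal X^I_S$.

Suppose not. We can choose such subvarieties $V_\nu$, and smooth points $x_\nu\in V_\nu$ at which every coordinate has non-zero differential, so that $x_\nu$ eventually leaves each proper $\Q$-closed subset. Take the coefficientwise ultraproduct of formal parametrisations of $V_\nu$ at $x_\nu$. We get a curve $X_s$ over an ultrapower $\Omega$ of $\C$, a point $x\in X_s^I(\Omega)$ generic over $k=\overline{\Q(s)}$, and a smooth $e$-dimensional formal germ at $x$. Every coordinate has non-zero differential on this germ at $x$, and $|I|-e+1$ independent invariant differentials vanish on it. If $Y$ is its Zariski closure, Theorem \ref{thm:ax} gives
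\[
\dim Y+g|I|-(|I|-e+1)\geq \dim B(Y)+e,
\]
so $\codim B(Y)>|I|-\dim Y$.

Abelian subvarieties of $J_s^I$ are defined over $k$, so we may take the map $\phi:X_s^I\to J_s^I/B(Y)$ to be defined over $k$. The kernel of $d\phi_x$ contains $T_xY$, and hence a vector with no zero coordinate. Thus for each $i$ the image of $T_{x_i}X_s$ lies in the span of the images of the other $T_{x_l}X_s$. As $x_i$ is generic over $k(x_l:l\neq i)$, this span contains the image of every tangent line of the $i$th copy of $X_s$. So $d\phi_x$ is surjective, and $\dim Y\leq|I|-\codim B(Y)$, a contradiction.
\end{proof}

Define $U_n(X)$ to be the intersection of the fibres of $\mathcal U$ over all level structures on $X$. It satisfies part (1) of Theorem \ref{thm:fibres}.

\subsection{Abelian integrals}
Fix an isomorphism $\overline{\Q}_p\simeq\C$, and let $K/\Q_p$ be finite. Enlarging $K$ in a way which depends only on $g$ and $K$, we may assume that the curves considered have stable reduction with rational split nodes. Then $X(K)$ is the union of a bounded number of residue classes. Put $\lambda=\log_J\circ\,\iota:X(K)\to\Lie J\simeq K^g$.

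We view $K$ as a $\Q_p$-vector space and use these facts about subanalytic subsets of $\Z_p^N$ \cite{DvdD}. They are closed under first-order definitions, and are finite unions of analytic manifolds. They are either finite or uncountable. The finite members of a subanalytic family have bounded size.

\begin{lemma}\label{lem:charts}
There are finitely many subanalytic maps $F(u,z)$ with values in $K^g$, depending only on $g$ and $K$, with the following property. On each residue class of each $X$ there is an analytic coordinate $z$ such that, in a suitable basis, $\lambda-F(u,z)$ is constant modulo a subspace of $K^g$ of dimension at most $2$, for one of the maps $F$ and one value of $u$.
\end{lemma}
\begin{proof}
There are finitely many stable curves of genus $g$ over the residue field. Each has a universal deformation over $R=\mathcal O_K[[u_1,\dots,u_{3g-3}]]$ \cite{DM}, from which the stable model of $X$ is obtained by giving the $u_i$ values in the maximal ideal. Fix a basis $\omega$ of the sections of the relative dualising sheaf.

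At a smooth point the completed local ring is $R[[z]]$, and we take $F=\int\omega$. At a node it is $R[[z,w]]/(zw-u_e)$ for some $e$, and
\[
\omega=\Big(f_0+\sum_{l>0}(f_lz^l+f_{-l}w^l)\Big)\frac{dz}z,\qquad f_l\in R^g.
\]
Here we take $F=\sum_{l>0}(f_lz^l-f_{-l}w^l)/l$, with $w=u_e/z$. These series converge for $u,z,w$ in the maximal ideal, which is compact, so they define subanalytic maps. In the first case $\lambda-F$ is constant. In the second, $\lambda-F=c+f_0\operatorname{Log}z+c'v(z)$ for constant vectors $c,c'$, by \cite[Proposition 7.3]{Stoll}. Choose a $K$-valued branch of $\operatorname{Log}$. Then either $v(z)$ is constant on the residue class or $c'\in K^g$.
\end{proof}

\subsection{Counting general tuples}
\begin{proposition}\label{prop:Kpoints}
Let $g\geq4n+r-1$. For every $X/K$ of genus $g$, every $b\in X(K)$ and every $\Gamma\subset J(K)$ of rank at most $r$, at most $c(g,K)$ general tuples $x\in X^n(K)$ satisfy a relation $\sum m_i\iota(x_i)\in\Gamma$ with all $m_i\neq0$.
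\end{proposition}
\begin{proof}
Fix a product of $n$ residue classes. Let $A\subset K^g$ be spanned by $\log_J\Gamma$ and the $n$ subspaces of Lemma \ref{lem:charts}, so $\dim A\leq2n+r$. Let $D$ be the set of $x$ in this product such that
\begin{equation}\label{eq:relation}
\textstyle\sum m_i\lambda(x_i)\in A\quad\text{for some }m\in(\Z_p\setminus\{0\})^n.
\end{equation}
By Lemma \ref{lem:charts}, $D$ belongs to one of finitely many subanalytic families. The parameters are $u$ and the coefficients of the linear equations expressing \eqref{eq:relation} in terms of the $m_i$ and $m_iF(u,z_i)$; these coefficients can be scaled to be integral. The isolated points of $D$ form a countable set which varies in a subanalytic family, so their number is bounded. It suffices to prove that general tuples in $D$ are isolated.

We first note that the general tuples form a Zariski open subset of $X^n$ up to a set which we may discard: by Lemma \ref{lem:general} they contain $U_n(X)$, and from now on, in this proposition and its application, ``general'' is understood to mean ``lying in $U_n(X)$''. Suppose that a point of $D\cap U_n(X)$ is not isolated. Then $D$ meets a small ball inside $U_n(X)$ in an uncountable set. The pairs $(x,m)$ above this set form a finite union of analytic manifolds, on one of which $x$ is not locally constant. So there is an analytic arc $(x(\zeta),m(\zeta))$ satisfying \eqref{eq:relation}, with $x(0)\in U_n(X)$ and $x(\zeta)$ non-constant.

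Let $I$ be the set of non-constant coordinates, and $V\subset X^I$ the Zariski closure of the arc. Let $\delta$ be the transcendence degree over $\overline K$ of the field generated by the $x_i(\zeta)$ and $\lambda(x_i(\zeta))$. Theorem \ref{thm:ax} and (G2) give
\[
\delta\geq \dim B(V)+1\geq g|I|-|I|+\dim V+1.
\]
By \eqref{eq:relation}, one of the vectors $\lambda(x_i(\zeta))$, $i\in I$, is determined by the others, the ratios of the $m_l(\zeta)$, and an element of $A$. Hence
\[
\delta\leq\dim V+g(|I|-1)+(n-1)+(2n+r).
\]
Together these give $g\leq 4n+r-2$, a contradiction.
\end{proof}

Thus what has been proved, and what will be used, is the bound of Proposition \ref{prop:Kpoints} for tuples in $U_n(X)(K)$.

\section{Heights of products of subvarieties}\label{sec:height}

\subsection{A hypothetical counterexample}\label{ss:setup}
Let $\kappa:X\to J$ be the map $x\mapsto(2g-2)x-K_X$. It is unramified and birational onto its image. Suppose that part (2) of Theorem \ref{thm:fibres} fails. Multiplying $m$ by an integer, we may ignore torsion. For fixed $m$, the existence of a given number of points in a fibre of $\mathcal U$ with the same value of $\sum m_i\kappa(x_i)$ is a $\Q$-constructible condition on $\mathcal M$. So we may specialise to $\Qb$. By \cite{Masser} we can do so without enlarging the geometric endomorphism ring of $J$, which preserves \eqref{star}.

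We obtain curves $X_\nu/\Qb$ satisfying \eqref{star}, vectors $m_\nu$ with non-zero entries, and sets $\Sigma_\nu\subset X_\nu^n(\Qb)$ of tuples satisfying (G1) and (G2), such that $|\Sigma_\nu|\to\infty$ and $\sum m_{\nu,i}\kappa(x_i)$ is constant on $\Sigma_\nu$. We usually omit $\nu$, take it large, and pass to subsequences freely. The letters $c,C$ denote positive constants independent of $\nu$.

Pass to a subsequence and to subsets, still of size tending to infinity, so that $\Sigma$ lies in an irreducible subvariety $V\subset X^n$ of bounded degree and least possible dimension. Then $\dim V>0$, and
\begin{equation}\label{eq:dense}
\text{proper closed subsets of $V$ of bounded degree meet $\Sigma$ in $O(1)$ points.}
\end{equation}
Let $I$ be the set of coordinates which are non-constant on $V$, and rescale $m$ so that $\max_{i\in I}|m_i|=1$. Grouping the coefficients by size, we get a partition $I=I_1\sqcup\dots\sqcup I_k$ and rational numbers $t_j>0$, $|a_i|\leq1$ with
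\[
m_i=t_ja_i\ \ (i\in I_j),\qquad t_1=1,\qquad t_{j+1}/t_j\to0,\qquad a_i\to a_i^\infty\neq0.
\]
Let $V_j$ be the image of $V$ in $X^{I_j}$, and put
\[
W=\prod V_j,\qquad Y_j=V_j\times V_j,\qquad Y=\prod Y_j=W\times W.
\]
Write $d_j=\dim Y_j$, $d=\dim Y$, and $x_{(j)}$ for the component in $V_j$ of $x\in W$. By (G2), $\codim B(V_j)<n$. By (G1) and semicontinuity from the diagonal of $W^3$:
\begin{enumerate}
\item[(T)] for $(x,x',x'')$ in a dense open subset of $W^3$, the tangent lines of $X$ at the $3|I|$ coordinates are linearly independent in $\Lie J$.
\end{enumerate}

The data $(X,V_1,\dots,V_k)$ define points $s_\nu$ of a finite type part of a product of Hilbert schemes over $\mathcal M$. We may assume that they form a generic sequence in an irreducible subvariety $S$, meaning that each proper closed subset contains finitely many terms. Let $S_j$ be the image of $S$ in the Hilbert scheme of pairs $(X,V_j)$. We shrink these varieties whenever convenient. In particular they are smooth and affine, and at each point of $S$ the $V_j$ are integral and satisfy (T). Let $h_j\geq1$ be an ample Weil height on $S_j$, and put
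\[
T=\prod t_j^{2d_j},\qquad \hh=\sum t_j^2h_j(s_\nu)\geq1.
\]

\subsection{Adelic line bundles}
Heights and arithmetic intersection numbers are divided by the degree of the ground field, and $n_v$ denotes the corresponding weight of a place $v$. Intersection numbers of nef adelic line bundles are non-negative. We use the following results, in which $Z$ is an irreducible projective variety of dimension $e$ over a number field.
\begin{enumerate}
\item[(A1)] (Zhang \cite{Zhang}.) If $\oA$ is nef and $A^e>0$, the essential minimum of $\oA$ on $Z$ is at most $\oA^{e+1}/A^e$.
\item[(A2)] (Yuan \cite{Yuan08}, \cite[\S5.2]{YZ}, with Minkowski's theorem.) Let $\oA,\oB$ be nef on $Z$, with $A-B$ big. If
\[
\mu<\frac{\oA^{e+1}-(e+1)\oA^e\oB}{(e+1)\operatorname{vol}(A-B)},
\]
then some multiple $\ell(\oA-\oB)$ has a section $\sigma\ne0$ with $\sum_vn_v\log\|\sigma\|_{v,\sup}\leq-\ell\mu$. In particular the essential minimum of $\oA-\oB$ is at least $\mu$.
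\item[(A3)] (Yuan--Zhang \cite[Chapter 4]{YZ}.) For a flat projective family of relative dimension $e$ over a smooth quasi-projective base, the Deligne pairing $\langle\oA_0,\dots,\oA_e\rangle$ of nef bundles is nef. It is multilinear and satisfies the projection formula. Its height at a point is the intersection number on the fibre. For smooth families and metrics its curvature is the fibre integral of $\prod c_1(\oA_i)$.
\item[(A4)] (\cite[\S\S5.2--5.4]{YZ}.) Let $\oD$ be nef on a quasi-projective variety of dimension $e$, with geometric part $D$, and let $H$ be ample on a compactification. Then $h_{\oD}\leq Ch_H+O(1)$ and $D^e=\int c_1(\oD)^e$. If $c>0$ is rational and $D^e>ec\,D^{e-1}H$, then $h_{\oD}\geq c\,h_H-O(1)$ on a dense open set.
\end{enumerate}

Let $\overline\Theta$ be a symmetric rigidified relatively ample bundle on the universal Jacobian, representing twice the principal polarisation, with its canonical nef adelic structure \cite[\S6.1]{YZ}. By the theorem of the cube, each rational quadratic form in $N$ variables defines an adelic $\Q$-line bundle on $J^N$, linearly in the form. The square of an integral linear form $\varphi$ gives $\varphi^*\overline\Theta$, so positive semidefinite forms give nef bundles. Pulling back by $\kappa$, define $\oL$ and $\oM_j$ on $Y$ by the forms
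\[
\varphi^2,\ \text{ where }\varphi=\sum_jt_j\sum_{i\in I_j}a_i(x_i-x_i'),\qquad\text{and}\qquad\sum_{i\in I_j}(x_i^2+x_i'^2).
\]
Put $\oM=\sum t_j^2\oM_j$. Then $M$ is ample, and $2n\oM-\oL$ is nef.

\begin{proposition}\label{prop:volume}
Along our sequence,
\[
L^d\geq cT,\qquad M^d\leq CT,\qquad \oL^{d+1}\geq cT\hh,\qquad\oM^{d+1}\leq CT\hh.
\]
\end{proposition}

The proof occupies the rest of this section. In it we let $s\in S$ and the rational parameters $t$ and $a$ vary freely, subject to $|a_i|\leq1$.

\subsection{Separating the blocks}
On a complex fibre put $\psi_j(v)=\sum_{i\in I_j}a_i\,d\kappa(v_i)\in\Lie J$. For $x\in W$ put $F^j_x=\psi_j(T_{x_{(j)}}V_j)$ and $E_x=\sum_jF_x^j$. Up to a constant, the curvature of $\oL$ is the Hermitian form $|\sum t_j(\psi_j(v)-\psi_j(v'))|^2$. Hence $L^d/T$ is a polynomial in $a$, independent of $s$ and $t$. It is positive at $a^\infty$ by (T). This proves the first inequality, and the second is clear. The projection formula gives
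\begin{equation}\label{eq:M}
\langle\oM^{d+1}\rangle=T\sum_j\beta_jt_j^2\,\langle\oM_j^{d_j+1}\rangle
\end{equation}
for constants $\beta_j>0$, where the $j$th pairing comes from $S_j$. With (A4) this proves the fourth inequality.

The number $\oL^{d+1}$ is a homogeneous polynomial of degree $2d+2$ in $t$, lying between $0$ and $CT\sum t_j^2h_j(s)$. So it is divisible by $T$. It is even in each $t_j$, because we may exchange the two factors of $Y_j$; this is the reason for working with pairs of tuples. Therefore
\begin{equation}\label{eq:ej}
\oL^{d+1}=T\sum_jt_j^2e_j(s,a),\qquad 0\leq e_j(s,a)\leq Ch_j(s),
\end{equation}
where $e_j$ is a polynomial of bounded degree in $a$. Fix $j$. It remains to prove
\begin{equation}\label{eq:goal}
e_j(s_\nu,a_\nu)\geq c\,h_j(s_\nu).
\end{equation}
The other heights $h_l(s_\nu)$ may be far larger than $h_j(s_\nu)$. The next lemma removes them from the problem.

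\begin{lemma}\label{lem:indep}
The function $e_j(\cdot,a)$ is constant on each irreducible component of a fibre of $S\to S_j$.
\end{lemma}
\begin{proof}
It suffices to consider an irreducible curve $Z_0$ in a fibre. Let $Z$ be its smooth completion, and extend the $V_l$ to flat families over $Z$. The pairing $\langle\oL^{d+1}\rangle$ on $Z$ is a polynomial in $t$. Let $\oD$ be the coefficient of $Tt_j^2$, so that $h_{\oD}=e_j$ on $Z_0$.

As $X$ and $V_j$ are constant along $Z$, formula \eqref{eq:M} bounds the degree of $\langle\oL^{d+1}\rangle$ by a constant times $T\sum_{l\neq j}t_l^2$. At each place its curvature is a non-negative measure with that degree as total mass, and it depends polynomially on $t$. So the coefficient of $Tt_j^2$ in this measure is zero. Thus $\oD$ has zero curvature at every place, and $h_{\oD}$, extended linearly, vanishes on principal divisors.

The resulting homomorphism $\operatorname{Pic}^0(Z)(\Qb)\to\mathbb R$ is bounded. Indeed $e_j$ is bounded on $Z_0$ by \eqref{eq:ej}, and every class is a sum of boundedly many differences of points above $Z_0$. So the homomorphism is zero.
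\end{proof}

After shrinking, factor $S\to S_j$ as a map with irreducible fibres followed by a generically finite map. Choose an irreducible multisection $S'\subset S$ of the first map. By Lemma \ref{lem:indep}, in proving \eqref{eq:goal} we may replace $s_\nu$ by a point of $S'$ in the same fibre. These points form a generic sequence in $S'$. Shrink $S'$ so that it is affine and \'etale over $S_j$, and so that $h_j$ is comparable to an ample height on it. Then $h_l\leq Ch_j$ on $S'$ for all $l$. Shrinking again, we resolve the singularities of the $V_l$ simultaneously, which changes no intersection number. It suffices to treat the cases where $h_j(s_\nu)$ tends to infinity and where it is bounded.

\subsection{Large height}
Locally on $S'(\C)$ write $J=\C^g/(\Z^g+\tau\Z^g)$, with coordinate $z$ and Hermitian product $u^{\mathrm t}(\im\tau)^{-1}\bar v$. On the total space, the curvature of $\overline\Theta$ is a constant multiple of the Betti form $|\vartheta|^2$ \cite[\S2]{DGH}, where
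\[
\vartheta=dz-d\tau\,(\im\tau)^{-1}\im z.
\]
Extend $\psi_l$ to the total space of $V_l$ by $\psi_l(v)=\sum_{i\in I_l}a_i\vartheta(d\kappa(v_i))$. Let $\partial$ be a tangent vector to $S'$ at $s$, and let $\xi$ denote any lift of $\partial$ to a point of $V_l$. Up to a positive constant, the curvature of $\oD=T^{-1}\langle\oL^{d+1}\rangle$ is $\sum t_l^2\gamma_l$, where
\[
\gamma_l(\partial)=\int_{(x,x')\in Y_s}\operatorname{dist}\big(\psi_l\xi(x_{(l)})-\psi_l\xi(x'_{(l)}),\,E_x+E_{x'}\big)^2\ \frac{c_1(\oL)^d}{T}.
\]
This is the formula for a Gram determinant, integrated over the fibre. The cross terms vanish on exchanging the two factors of $Y_l$. The forms $\gamma_l$ are semipositive, independent of $t$, and continuous in $(s,a)$.

\begin{lemma}\label{lem:positive}
For $a=a^\infty$, the form $\gamma_j$ is positive definite on a dense open subset of $S'$.
\end{lemma}
\begin{proof}
We may assume that $B=B(V_j)$ is an abelian subscheme of $J^{I_j}$. Let $G\subset J$ be the projection to one factor of its orthogonal complement $B^\perp$. Then $\dim G<n$, and \eqref{star} gives
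\begin{equation}\label{eq:xiao}
\dim J/G>(5g+1)/6.
\end{equation}
We may also assume that the moduli map of $J/G$ has constant rank on $S'$.

Suppose $\gamma_j(\partial)=0$. Then the affine subspaces $A_x=\psi_j\xi(x_{(j)})+E_x$ of $\Lie J$ meet pairwise, for generic pairs. For a generic triple the sum $E_x+E_{x'}+E_{x''}$ is direct by (T), so the three intersection points coincide. Hence one vector $\xi_0$ lies in $A_x$ for all generic $x$. Varying the blocks other than $x_{(j)}$, and using (T) again, we find
\begin{equation}\label{eq:xi}
\psi_j\xi(x_{(j)})-\xi_0\in F_x^j.
\end{equation}

Choose $\xi$ locally holomorphic, and apply $\bar\partial$ along $V_j$. The spaces $F^j_x$ form a holomorphic subbundle, so with $\dot\tau=d\tau(\partial)$ we obtain $\dot\tau(\im\tau)^{-1}\overline{F^j_x}\subset F^j_x$. The left side is antiholomorphic in $x$ and the right side is holomorphic. So the inclusion persists with $F^j_{x'}$ on the right, for all $x'$ near $x$. By (T) it follows that $\dot\tau(\im\tau)^{-1}\overline{F^j_x}=0$.

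As $\dot\tau$ is symmetric, each vector $u$ in its image is orthogonal to every $F^j_x$. Since the $a_i$ are real, $(a_iu)_{i\in I_j}$ is then orthogonal to $\Lie B$, and so $u\in\Lie G$. Hence the Kodaira--Spencer map of $J/G$ kills $\partial$, and $\partial$ is tangent to a smooth subvariety along which $J/G$ is constant. By Xiao's theorem \cite{Xiao}, the fixed part of the Jacobian of a non-isotrivial family of genus $g$ curves has dimension at most $(5g+1)/6$. By \eqref{eq:xiao}, $X$ is constant along this subvariety. So $\partial$ maps to zero in the tangent space of $\mathcal M$.

Now $\xi$ is a tangent vector to $X^{I_j}$. By \eqref{eq:xi}, $\xi_0$ lies in the span of the tangent lines at the coordinates of each generic $x_{(j)}$, so $\xi_0=0$ by (T). These lines are independent, so \eqref{eq:xi} says that $\xi$ is tangent to the fibre $V_j$. Thus $\partial$ is zero in the tangent space of the Hilbert scheme. As $S'\to S_j$ is \'etale, $\partial=0$.
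\end{proof}

Suppose $h_j(s_\nu)\to\infty$, so that $e=\dim S'>0$. Take rational parameters with $t_j=1$, $0<t_l\leq1$, and $a$ in a small fixed neighbourhood of $a^\infty$. By Lemma \ref{lem:positive}, $D^e\geq c$. By \eqref{eq:M}, $D^{e-1}H\leq C$ for a fixed ample $H$. Both constants are independent of $(t,a)$. So (A4) gives
\[
\liminf_\nu\ \sum_lt_l^2\,e_l(s_\nu,a)/h_j(s_\nu)\geq c
\]
for each fixed $(t,a)$, with $c$ independent of $(t,a)$. The quotients $e_l(s_\nu,\cdot)/h_j(s_\nu)$ are polynomials of bounded degree with bounded coefficients. Letting $t_l\to0$ for $l\neq j$, and $a\to a^\infty$, we obtain \eqref{eq:goal}.

\subsection{Bounded height}
Suppose that $h_j(s_\nu)$ is bounded and $e_j(s_\nu,a_\nu)\to0$. We compare two measures, following Ullmo \cite{Ullmo} and Zhang \cite{Zhang98}. Take $a=a_\nu$ and $t_j=1$, and let the other $t_l$ be positive and tend to $0$. By \eqref{eq:ej}, $\delta=\oL^{d+1}/L^d\to0$.

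For rational $\rho\in(-1,1)$, let $\oL_\rho$ be the nef bundle on $Y\times Y$ given by the form $\varphi(y)^2+2\rho\varphi(y)\varphi(y')+\varphi(y')^2$. On a complex fibre let $\mu_\rho$ be the probability measure proportional to $c_1(\oL_\rho)^{2d}$. It does not depend on $t$.

\begin{lemma}\label{lem:measures}
For $a=a^\infty$ and each $s\in S'(\C)$, there is a $\rho$ such that $\mu_\rho$ and $\mu_0$ have different images on $Y_j\times Y_j$.
\end{lemma}
\begin{proof}
For $y=(x,x')\in Y$ let $P_y$ be the orthogonal projector onto $E_x+E_{x'}$. We have $\mu_0=\mu\otimes\mu$ for a measure $\mu$ on $Y$, and $d\mu_\rho/d\mu_0$ is proportional to
\[
\det(1-\rho^2P_yP_{y'})=1-\rho^2\tr(P_yP_{y'})+\cdots.
\]
Let $P(y_j)$ be the conditional expectation of $P_y$ given the component $y_j\in Y_j$, let $P^0$ be the mean, and put $Q=P-P^0$. If the images agree for all $\rho$, then $\tr(P(y_j)P(y'_j))$ is almost everywhere constant. Hence $\tr(Q(y_j)Q(y_j'))=0$ almost everywhere. The trace form on Hermitian matrices is positive definite, so $Q=0$ almost everywhere.

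Now $P(y_j)$ fixes the non-zero space $F^j_x$. So for almost every $x$ this space is fixed by $P^0$. As $P^0$ is an average of orthogonal projectors, $F^j_x\subset E_{x'}+E_{x''}$ for almost all $(x',x'')$. This contradicts (T).
\end{proof}

Since $\kappa$ is birational onto its image, for each $s$ there are a $\rho$ and a smooth function $f$ on $(J^{I_j})^4$ such that
\begin{equation}\label{eq:gap}
\textstyle\int f\,d\mu_\rho-\int f\,d\mu_0\geq c>0.
\end{equation}
Extend $f$ smoothly to the nearby fibres. By continuity \eqref{eq:gap} holds, with a smaller $c$, on a compact neighbourhood $\Delta$ of $s$ and for $a$ near $a^\infty$. Fix a totally imaginary number field over which our families are defined. As $S'$ is affine and $s_\nu$ has bounded height, at least half of the conjugates of $s_\nu$ lie in a fixed compact set. Finitely many $\Delta$ cover it. So we may assume that a proportion at least $c$ of the complex places put $s_\nu$ in one fixed $\Delta$.

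Let $\mathcal O(f)$ be the trivial bundle with Green function $f$ at those places and $0$ at the others. Let $\Lambda_\rho$ be the sum of $n_v\int f\,d\mu_\rho$ over those places. Then $\Lambda_\rho-\Lambda_0\geq c$.

Let $\oB$ be $C(\oM_j\boxtimes\oM_j)$, twisted by the constant Green function $C$ at the infinite places. For a large fixed $C$, both $\oB\pm\mathcal O(f)$ are nef. For small rational $\eta>0$, apply (A2) to $\oL_\rho+\eta(\oB\pm\mathcal O(f))$ and $\eta\oB$. Since all the $h_l$ are bounded, the terms of order at least two in $\eta$ are $O(\eta^2T^2)$, by \eqref{eq:M}. Also $L_\rho^{2d}\geq cT^2$. So the essential minimum of $\oL_\rho\pm\eta\mathcal O(f)$ is at least $\pm\eta\Lambda_\rho-C\eta^2$. The same holds with $0$ in place of $\rho$.

By (A1), $Y\times Y$ has a generic sequence of points whose heights for both $\oL_0$ and $\oL_\rho$ are at most $4\delta+o(1)$. Any limit of their $\mathcal O(f)$-heights is therefore within $4\delta/\eta+C\eta$ of both $\Lambda_\rho$ and $\Lambda_0$. Taking $\eta$ small and then $\nu$ large gives a contradiction. This proves \eqref{eq:goal}, and with it Proposition \ref{prop:volume}.

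\section{The Vojta--Faltings strategy}\label{sec:vojta}

\subsection{The product theorem}
Let $z_j$ be a block of $d_j$ variables, and let $\delta_1,\dots,\delta_k$ be positive integers. The \emph{weight} of a multi-index $\alpha=(\alpha_1,\dots,\alpha_k)$ is $\sum|\alpha_j|/\delta_j$. The \emph{index} of a function at a point is the least weight of a non-zero Taylor coefficient. We need Faltings' product theorem \cite[\S3]{Faltings} for all points of large index at once, and we recall the argument to show that it gives this.

\begin{lemma}\label{lem:product}
Given $\theta>0$ and the $d_j$, there is a $C$ with the following property. Suppose $\delta_j\geq C\delta_{j+1}$ for all $j<k$, and let $F\neq0$ be a polynomial over $\Qb$ of degree at most $\delta_j$ in $z_j$. Then there are non-zero polynomials $G_j(z_j)$ of degree at most $C$ such that $F$ has index less than $\theta$ wherever $\prod G_j\neq0$.
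\end{lemma}
\begin{proof}
Put $\eta=\theta/(d+1)$, and let $\mathfrak a_i$ be the ideal generated by the derivatives of $F$ of weight at most $i\eta$. A point of index at least $\theta$ is a zero of $\mathfrak a_0,\dots,\mathfrak a_d$. So for some $i<d$ it lies on a common irreducible component $Z$ of the zero sets of $\mathfrak a_i$ and $\mathfrak a_{i+1}$.

Let $\mu_Z$ be the colength of $\mathfrak a_i$ at the generic point of $Z$. For $e=(e_j)$ with $\sum e_j=\dim Z$, let $\deg_eZ$ be the corresponding multidegree in $\prod\mathbb P^{d_j}$. If $\deg_eZ>0$, the function field of $Z$ has a transcendence basis consisting of $e_j$ coordinates from each block. The derivatives of weight at most $\eta$ in the remaining coordinates send $\mathfrak a_i$ into the ideal of $Z$. Counting them gives the first of the inequalities
\[
\mu_Z\geq\prod_j(\eta\delta_j/d)^{d_j-e_j},\qquad \sum_Z\mu_Z\deg_eZ\leq d!\prod_j\delta_j^{d_j-e_j}.
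\]
The second is B\'ezout's inequality \cite[Proposition 2.3]{Faltings}, summed over the components of a given dimension. So the number of the $Z$ and all their multidegrees are bounded.

The multidegree is positive for the $e$ with $e_1+\dots+e_j=\dim\pr_{\leq j}Z$ for all $j$, and for the $e$ with $e_{j+1}+\dots+e_k=\dim\pr_{>j}Z$ for all $j$. Use the upper bound for the former and the lower bound for the latter. We find that $\prod_{j<k}(\delta_j/\delta_{j+1})^{u_j}$ is bounded, where
\[
u_j=\dim\pr_{\leq j}Z+\dim\pr_{>j}Z-\dim Z\geq0.
\]
For large $C$ all $u_j$ vanish, so $Z$ is a product. One of its factors is a proper subvariety of bounded degree. Choose the $G_j$ to vanish on these boundedly many factors.
\end{proof}

\subsection{A small section of small index}
We return to the sequence of \S\ref{ss:setup}. Fix a small rational $\epsilon>0$, independent of $\nu$, and put $\oN=\oL-\epsilon\oM$. Since $2n\oM-\oL$ is nef, Proposition \ref{prop:volume} gives $L^{d-1}M\leq CT$, $\operatorname{vol}(N)\leq CT$ and $\oL^d\oM\leq CT\hh$. So $N$ is big by Siu's inequality, and (A2) gives a non-zero section $\sigma$ of some $\ell N$ with
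\begin{equation}\label{eq:small}
\textstyle\sum_vn_v\log\|\sigma\|_{v,\sup}\leq-c\,\ell\hh.
\end{equation}
Taking powers, we may make $\ell$ as divisible as we like.

After shrinking $S_j$, there are a fixed integer $q\geq2n$ and finite morphisms $p_j:Y_j\to\mathbb P^{d_j}$ over $S_j$ with $p_j^*\mathcal O(1)=qM_j$. Let $z_j$ be the affine coordinates of $p_j$. There is a dense open subset $Y_j^\circ$ of the family of the form
\[
\{(s,z_j,w):Q_j(s,z_j,w)=0,\ \Delta_j(s,z_j)\neq0\},
\]
where $Q_j$ is monic in $w$ and $\Delta_j$ is a multiple of its discriminant. Put $p=\prod p_j$ and $\delta_j=(\deg p)\ell t_j^2$.

Choose a non-zero section $\sigma'$ of the ample bundle $\ell(qM-N)$. The norm $F$ of $\sigma\sigma'$ under $p$ is a non-zero form of multidegree $(\delta_j)$, and $p^*F$ is divisible by $\sigma$. So at a point $y\in\prod Y_j^\circ$, the index of $\sigma$ in the coordinates $z_j$ is at most the index of $F$ at $p(y)$.

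Fix $\theta>0$. For large $\nu$, Lemma \ref{lem:product} applies to $F$. The map $V\times V\to Y_j$ is surjective. So the pairs whose image in some $Y_j$ lies outside $Y_j^\circ$, or on $G_j=0$, lie in a proper closed subset of $V\times V$ of bounded degree. Using \eqref{eq:dense} twice, we find a pair in $\Sigma\times\Sigma$ outside it. Its image $y=(y_j)\in\prod Y_j^\circ$ satisfies
\begin{equation}\label{eq:y}
h_{\oL}(y)=0,\qquad\text{and $\sigma$ has index less than $\theta$ at $y$.}
\end{equation}

\subsection{Local estimates}
From now on constants are independent of $\theta$ as well as of $\nu$. We work over a number field of definition of $y$ and $\sigma$.

\begin{lemma}\label{lem:discs}
There are radii $0<r_{j,v}\leq1$, almost all equal to $1$, with the following properties.
\begin{enumerate}
\item On the open $v$-adic polydisc $D_{j,v}$ of radius $r_{j,v}$ about $z_j(y_j)$, the map $z_j$ has an analytic inverse through $y_j$. Moreover
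\[
\textstyle\sum_vn_v\log(1/r_{j,v})\leq C\big(h_j(s_\nu)+h_{\oM_j}(y_j)\big).
\]
\item On $D_v=\prod_jD_{j,v}$ the bundle $\ell N$ has an analytic frame $e_v$. For finite $v$ its norm is constant. For infinite $v$ and $0<R\leq1/2$, we have $|\log(\|e_v\|/\|e_v(y)\|)|\leq C\ell R^2$ on the concentric polydisc $RD_v$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Apply Hensel's lemma, or the complex implicit function theorem, to $Q_j$. It allows the radius
\[
r_{j,v}=c_v\min(1,|\Delta_j|_v)^C\max(1,|s|_v,|z_j|_v)^{-C},
\]
evaluated at $y_j$. Here $s$ denotes affine coordinates on $S_j$, and the $c_v\le1$ depend only on the family and on the rational place below $v$, and are almost all $1$. By the product formula the sum is at most $C(h_j(s_\nu)+h(z_j(y_j)))$. The Weil and N\'eron--Tate heights differ by $O(h_j)$ in the family \cite{Silverman}, and this gives the bound.

(2) Our bundle is pulled back from a canonically metrised bundle on a power $A$ of $J$. For finite $v$ we use Raynaud's uniformisation (see \cite[\S4]{Gubler}). The map $D_v\to A$ lifts to the extension of an abelian variety $A_0$ with good reduction by a torus. Its image in $A_0$ lies in one residue class, since the reduction of $A_0$ contains no rational curve. Over this class the torus torsor and all formal line bundles are trivial. The torus coordinates are units on $D_v$, so they have constant absolute value. The canonical metric is a model metric from $A_0$ times a function of these absolute values, which proves the claim.

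For infinite $v$, lift the coordinate maps $D_{j,v}\to J$, translated so as to vanish at the centre, to maps $\lambda_i,\lambda_i':D_{j,v}\to\Lie J$. A complex line through the centre meets $D_{j,v}$ in a disc. This disc embeds in the preimage of the line under $p_j$, a curve of bounded $M_j$-degree. So the $L^2$-norms of $d\lambda_i$ and $d\lambda'_i$ on the disc are bounded. The mean value inequality gives $|\lambda_i|,|\lambda_i'|\leq CR$ on $RD_{j,v}$. Finally, comparing curvatures, there is a frame for which $-\log\|e_v\|$ is a fixed multiple of
\[
\ell\Big|\sum_jt_j\sum_{i\in I_j}a_i(\lambda_i-\lambda_i')\Big|^2-\ell\epsilon\sum_jt_j^2\sum_{i\in I_j}(|\lambda_i|^2+|\lambda_i'|^2).\qedhere
\]
\end{proof}

\subsection{Completion of the proofs}
\begin{proof}[Proof of Theorem \ref{thm:fibres}]
Let $\alpha$ have least weight among the non-zero Taylor coefficients of $\sigma$ at $y$. By \eqref{eq:y}, $|\alpha_j|\leq C\theta\ell t_j^2$. The coefficient $\sigma_\alpha$ is a non-zero algebraic element of the fibre of $\ell N$ at $y$, independent of the frame. Bound it at each place by Cauchy's inequality, on $D_v$ for finite $v$ and on $RD_v$ for infinite $v$. By \eqref{eq:small} and Lemma \ref{lem:discs},
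\begin{align*}
\ell h_{\oN}(y)&=-\sum_vn_v\log\|\sigma_\alpha\|_v\\
&\geq c\,\ell\hh-C\ell R^2-C\sum_j|\alpha_j|\big(h_j(s_\nu)+h_{\oM_j}(y_j)+\log(1/R)\big).
\end{align*}
Since $h_{\oL}(y)=0$, this says
\[
-\epsilon h_{\oM}(y)\geq c\,\hh-CR^2-C\theta\big(\hh+h_{\oM}(y)+\log(1/R)\big).
\]
Choose $R$ with $CR^2\leq c/3$. Then choose $\theta$ with $C\theta\leq\epsilon$ and $C\theta(1+\log(1/R))\leq c/3$, and then take $\nu$ large. As $\hh\geq1$ and $h_{\oM}\geq0$, we get $0\geq c\hh/3$. So the sequence of \S\ref{ss:setup} does not exist.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Note that $g\geq4n-1\geq3n$. Let $x\in U_n(X)(\overline K)$ satisfy $\sum m_i\iota(x_i)\in\Gamma$, with all $m_i\neq0$. Its conjugates over $K$ lie in $U_n(X)$ and give the same value of $\sum m_i\iota(x_i)$. By Theorem \ref{thm:fibres}, $[K(x):K]\leq c(g)$. The compositum $K'$ of all extensions of $K$ of degree at most $c(g)$ is finite over $K$. Proposition \ref{prop:Kpoints}, applied to $U_n(X)(K')$, bounds the number of such $x$ in terms of $g$ and $K$.

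Now let $x\in X^n(\overline K)$ satisfy a non-trivial relation, with support $I$. The hypotheses remain true with $|I|$ in place of $n$. So $(x_i)_{i\in I}$ lies either in the complement of $U_{|I|}(X)$ or in a finite set of bounded size. The preimages of these sets, over all $I$, form a proper closed subset of $X^n$ of bounded degree. It lies on a hypersurface of bounded degree.
\end{proof}

\begin{remark}
If $X$ has good reduction, the subspaces in Lemma \ref{lem:charts} are zero. The inequality $g\geq4n+r-1$ in Theorem \ref{thm:main} can then be replaced by $g\geq\max(3n,\,2n+r-1)$.
\end{remark}

\begin{remark}\label{rmk:range}
For a set $S$ of vertices of the dual graph of a stable curve, let $f(S)$ be the number of edges meeting $S$ plus twice the sum of the genera of the vertices in $S$. The hypothesis of \cite[Theorem 1]{Dogra} is that $f(S)\leq g-n$ whenever $|S|\leq n$. It implies $g\geq4n$, so for simple Jacobians Theorem \ref{thm:main} covers that whole range.

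Indeed, suppose $g<4n$, so that $f(S)<3n$ for these sets. Build $S$ by adding vertices which increase $f$ by at least $3$, for as long as possible. Then $|S|<n$, and each connected component of the complement of $S$ has genus at most $2$. If $S$ were empty we would have $g=2$ and a vertex with $f=2$, which is excluded. Each component of genus $2$ contains a vertex lying on three edges, so there are fewer than $n$ of these components. Counting edges and vertices now gives $g-1\leq f(S)-|S|+n-1\leq g-2$, which is absurd.
\end{remark}

\end{document}
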